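\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Holonomy equals monodromy for the non-abelian quasi-holes\\ of the bosonic Moore--Read state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that adiabatic holonomy equals conformal block monodromy for the quasi-holes of the bosonic Moore--Read state at $\nu=1$ on the sphere. For any fixed even number of quasi-holes, the Ising conformal block wave functions are orthonormal in the physical $L^2$ metric, up to a common factor with explicit dependence on the positions. The error is smaller than every power of the particle number $N$ once the separations are much larger than $\log N$ magnetic lengths. Hence the quasi-holes are Ising anyons, with the predicted abelian phase. We also prove that each of them displaces half a particle, and that local observables do not detect the fusion channel. We make no screening assumption. The analytic input is the spectral gap of the parent Hamiltonian, recently proved by Seidel and Tang.
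\end{abstract}

\section{Introduction}

In this paper, we prove that the quasi-holes of the bosonic Pfaffian state obey non-abelian statistics. Moore and Read \cite{MR} wrote quantum Hall trial states as conformal blocks, and proposed that the braiding of quasi-holes can be read off from the analytic continuation of these blocks. Adiabatic transport, however, is governed by the Berry connection, which is defined by the $L^2$ inner product of the many-particle wave functions. The assertion that the two agree is the central part of the \emph{Moore--Read conjecture} \cite{HHSV}. Eum \cite{Eum} recently proved an asymptotic statement of this kind for Aharonov--Bohm fluxes in Laughlin states on Riemann surfaces, and suggested that quasi-hole positions could also be treated. We take up the quasi-hole problem for the Pfaffian state, where the monodromy is non-abelian.

The blocks and their monodromy are known explicitly \cite{NW,AS,BGN}, so the difficulty lies in the inner product. Read \cite{Read} argued that the blocks are orthonormal whenever a certain perturbation of the conformal field theory is massive. Bonderson, Gurarie and Nayak \cite{BGN} reduced orthonormality to screening in a two-component plasma, for which the evidence is numerical. There are also direct numerical checks \cite{TS,Bar,Wu,Wang}. For the abelian quasi-holes of a filled Landau level, a rigorous treatment is given in \cite{LLR}. Very recently, Seidel and Tang \cite{ST} gave a computer-assisted proof that the parent Hamiltonian of the bosonic Pfaffian has a uniform gap above its zero modes. They discuss the possible bearing of their estimates on screening, and point out that braiding requires further information about inner products. We know of no earlier proof of the conjecture for this state.

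Our result is Theorem \ref{main}. It determines the Gram matrix of the blocks for any fixed even number of well-separated quasi-holes. The holonomy of a braid is then its monodromy matrix times the Aharonov--Bohm phase of particles of charge $1/2$ and spin $5/16$. Along the way we show that a weak electric field, applied only near the quasi-holes, carries out the braid under the actual Schr\"odinger evolution. We review the states and state the theorem in Section \ref{sec2}.

The gap does not give the result by the usual arguments. The zero modes include all positions of the quasi-holes, so they are highly degenerate and locally distinguishable, and the gap says nothing directly about states with the quasi-holes held in place. In Section \ref{sec3} we get around this by counting dimensions. The gap lets us move small discs around the sphere by unitary operators on the zero modes. With $M$ quasi-holes there are only $O(N^M)$ zero modes, which is too few to accommodate $M+1$ movable defects. A state with $M$ pinned quasi-holes is therefore homogeneous and isotropic everywhere else.

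In Section \ref{sec4} we combine this with two exact Ward identities. They express the current and the stress tensor of the conformal field theory through local observables of nonzero angular momentum, and these vanish by isotropy. A contour integral then shows that moving one quasi-hole changes a block by a local anti-Hermitian operator. This implies the theorem.

\section{Review of Moore--Read states and the main result}\label{sec2}

\subsection{The parent Hamiltonian}

Throughout, $M\geq2$ is a fixed even integer, $N$ is a large even integer, and
\[
N_\Phi=N+\frac M2-2 .
\]
We use a stereographic coordinate $z$ on the sphere. The round distance $d$ is measured in magnetic lengths, so that the radius is $\sqrt{N_\Phi/2}$, and $B(x,r)$ is the closed disc of radius $r$ about $x$. Let $\mathcal H_N$ be the space of symmetric polynomials in $z_1,\dots,z_N$ of degree at most $N_\Phi$ in each variable, with the physical norm
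\[
\|\Phi\|^2=\int|\Phi|^2\prod_{j=1}^N\frac{d\mu(z_j)}{(1+|z_j|^2)^{N_\Phi}},\qquad
d\mu=\frac{N_\Phi+1}{\pi}\frac{d^2z}{(1+|z|^2)^2}.
\]
The rotation group $SU(2)$ acts unitarily on $\mathcal H_N$. The annihilation operators
\[
b(x)\Phi=\sqrt N\,(1+|x|^2)^{-N_\Phi/2}\,\Phi(x,\,\cdot\,)
\]
have norm at most $\sqrt N$ and are rotation covariant up to a phase. They satisfy
\begin{equation}\label{ccr}
[b(x),b(y)^\dagger]=k(x,y),\qquad k(x,x)=1,\qquad |k(x,y)|\leq e^{-d(x,y)^2/4}.
\end{equation}
The density, the pair density and the parent Hamiltonian are
\[
\varrho(x)=b(x)^\dagger b(x),\qquad h(x)=b(x)^{\dagger2}b(x)^2,\qquad H=\int b(x)^{\dagger3}b(x)^3\,d\mu(x).
\]
The space $\mathcal Z=\ker H\subset\mathcal H_N$ of \emph{zero modes} consists of the polynomials that vanish when three variables coincide. Let $P$ be the orthogonal projection onto it, and write $\widehat A=PAP$, regarded as an operator on $\mathcal Z$.

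\begin{theorem}[Seidel--Tang \cite{ST}]\label{gap}
Let $P_{ijk}$ project the particles $i,j,k$ onto total spin $3N_\Phi/2$. For all sufficiently large $N_\Phi$ and every particle number, the nonzero eigenvalues of $\sum_{i<j<k}P_{ijk}$ on bosonic states are at least $2/15$.
\end{theorem}

By Schur's lemma $H=\frac{6(N_\Phi+1)}{3N_\Phi+1}\sum P_{ijk}$, so $H$ has a gap of at least $4/15$. Three particles in one coherent state have maximal spin, so we also have
\begin{equation}\label{pointwise}
b(x)^{\dagger3}b(x)^3\leq6\sum P_{ijk}\leq3H .
\end{equation}
We need two more facts about zero modes, which are proved in Appendix \ref{app}. The first is a weak form of the counting in \cite{RR}.

\begin{lemma}\label{zero}
We have $\dim\mathcal Z\leq(N_\Phi+2)^M$. If $N$ is large and $\Omega$ covers at least $11/12$ of the area of the sphere, then the mean of $\widehat h(x)$ over $x\in\Omega$ is at least $1/6$ as an operator on $\mathcal Z$.
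\end{lemma}

For a vector field $v(z)\partial_z$ put $\dv v=v'-2\bar zv/(1+|z|^2)$. If $v$ is a polynomial of degree at most two, integration by parts gives
\begin{equation}\label{rot}
\sum_j\Big(v(z_j)\partial_{z_j}-\frac{N_\Phi}2v'(z_j)\Big)=-\frac{N_\Phi+2}{2}\int \dv v(y)\,\varrho(y)\,d\mu(y).
\end{equation}
The generators of rotations are $v=\zeta+i\theta z+\bar\zeta z^2$ with $\theta$ real, and for them $\dv v$ is purely imaginary.

\subsection{Conformal blocks and their monodromy}

Let $\mathcal F_\alpha(\eta;z)=\langle\prod_{a=1}^M\sigma(\eta_a)\prod_{j=1}^N\psi(z_j)\rangle_\alpha$ be the $2^{M/2-1}$ Ising conformal blocks, in the standard normalized basis of fusion channels. The Moore--Read quasi-hole states are
\begin{equation}\label{MRstate}
\Psi_\alpha(\eta;z)=\mathcal F_\alpha(\eta;z)\prod_{a<b}(\eta_a-\eta_b)^{1/4}\prod_{a,j}(z_j-\eta_a)^{1/2}\prod_{i<j}(z_i-z_j).
\end{equation}
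By a \emph{block} $\Psi$ we mean a linear combination of these with constant coefficients. Explicit Pfaffian formulas are given in \cite{NW,AS,BGN}. We use only the following standard properties, for which see these papers and \cite{BPZ,Kit}.

\begin{itemize}
\item[(B1)] The $\Psi_\alpha$ are linearly independent multi-valued holomorphic functions of the distinct points $\eta_a$, with values in $\mathcal H_N$.

\item[(B2)] $\mathcal F_\alpha$ is M\"obius covariant, with weight $1/2$ at each $z_j$ and $1/16$ at each $\eta_a$. Hence $\Psi_\alpha$ is invariant as a differential of order $-N_\Phi/2$ in each $z_j$ and of order $-\kappa/2$ in each $\eta_a$, where
\[
\kappa=\frac N2+\frac{M-1}4-\frac18=\frac{N_\Phi}2+\frac58 .
\]

\item[(B3)] Let $w_i$ run over $z_3,\dots,z_N,\eta_1,\dots,\eta_M$, with weights $\Delta_i$, and let $\mathcal F^-_\alpha$ be the block with the first two fermions omitted. The $\psi\psi$ operator product and the conformal Ward identity give
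\[
2u\,\mathcal F_\alpha\big|_{z_1=x+u,\,z_2=x-u}=(1+8u^2T)\mathcal F^-_\alpha+O(u^4),\qquad
T=\sum_i\Big(\frac{\Delta_i}{(x-w_i)^2}+\frac{\partial_{w_i}}{x-w_i}\Big).
\]

\item[(B4)] Continuation along a braid acts on the $\Psi_\alpha$ by a unitary matrix $\mathsf M$. For the exchange of $\eta_a$ and $\eta_{a+1}$ it is
\[
\mathsf M_a=e^{3\pi i/8}\exp\Big(\frac\pi4\gamma_a\gamma_{a+1}\Big),
\]
acting on a half-spin module for Clifford generators $\gamma_1,\dots,\gamma_M$.
\end{itemize}
Note that $\mathsf M_2,\dots,\mathsf M_{M-1}$ already act irreducibly. Indeed, they generate the even Clifford algebra on $M-1$ generators, which is the full matrix algebra of size $2^{M/2-1}$.

\subsection{The main result}

The physical Gram matrix is $(\mathbf G_N)_{\alpha\beta}(\eta)=\langle\Psi_\alpha(\eta),\Psi_\beta(\eta)\rangle$, and the Berry connection in the frame $(\Psi_\alpha)$ is $d+\mathbf G_N^{-1}\partial\mathbf G_N$. Let $\mathcal C_\ell$ be the set of configurations $\eta$ whose mutual distances are at least $\ell$. Put
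\[
\widetilde\Psi=\Psi\prod_a(1+|\eta_a|^2)^{-\kappa/2},\qquad
\vartheta=\kappa\sum_a\int\frac{\operatorname{Im}(\bar\eta_a\,d\eta_a)}{1+|\eta_a|^2},\qquad
\varrho_0=\frac{N_\Phi+2}{N_\Phi+1},
\]
where the integral is taken along a path of configurations. For a closed path, $\vartheta$ is $2\pi\kappa$ times the enclosed fraction of the sphere, counted with multiplicity.

\begin{theorem}\label{main}
Fix $M$ and an integer $p\geq1$. There are constants $C,c>0$ and numbers $C_N>0$ such that the following holds for all large even $N$ and all $\ell$ with
\[
C\log N\leq\ell\leq N^{1/(2M+2)}.
\]
\begin{enumerate}
\item[(i)] On $\mathcal C_\ell$, for every branch of the blocks,
\[
\mathbf G_N(\eta)=C_N\prod_{a=1}^M(1+|\eta_a|^2)^{\kappa}\,\big(\mathbf 1+\mathsf E_N(\eta)\big),\qquad \|\mathsf E_N\|+\|d\mathsf E_N\|\leq e^{-c\ell}.
\]
\item[(ii)] The holonomy of the Berry connection along a braid in $\mathcal C_\ell$, of length $L$ and with monodromy $\mathsf M$, is $e^{-i\vartheta}\,\mathsf M+O(Le^{-c\ell})$.
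\item[(iii)] Let $A=b(x_1)^\dagger\cdots b(x_p)^\dagger b(y_1)\cdots b(y_p)$, with all arguments in one disc of radius $c\ell$. The disc may contain a quasi-hole. For $\eta\in\mathcal C_\ell$, the matrix $C_N^{-1}\langle\widetilde\Psi_\alpha,A\widetilde\Psi_\beta\rangle$ is within $e^{-c\ell}$ of a scalar matrix.
\item[(iv)] For $\eta\in\mathcal C_\ell$, the expected density in any normalized block is $\varrho_0+O(e^{-c\ell})$ outside the discs $B(\eta_a,\ell/3)$, and
\[
\int_{B(\eta_a,\ell/3)}\big(\langle\varrho(y)\rangle-\varrho_0\big)\,d\mu(y)=-\frac12+O(e^{-c\ell}).
\]
\end{enumerate}
\end{theorem}

The upper bound on $\ell$ limits only the size of the error. For quasi-holes at macroscopic distances, the theorem applies with error $\exp(-cN^{1/(2M+2)})$.

\section{Local observables on the zero modes}\label{sec3}

In this section and the next, $r$ is a length with
\begin{equation}\label{range}
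C_0\log N\leq r\leq c_0N^{1/(2M+2)},\qquad\text{and}\qquad R=64(M+1)\,r,
\end{equation}
where $C_0$ is large and $c_0$ is small. Constants $C,c>0$ depend only on $M$ and $p$, and may change from line to line. We write
\[
Y\approx Y'\quad\text{if}\quad\|Y-Y'\|\leq N^Ce^{-cr}.
\]
Bounds of this form survive square roots and multiplication by powers of $N$.

An \emph{observable supported in} a set $U$ is a superposition of number-conserving monomials $b(x_1)^\dagger\cdots b(x_j)^\dagger b(y_1)\cdots b(y_j)$ of bounded degree, with arguments in $U$ and with coefficients of total variation at most $N^C$. Its norm is at most $N^C$. We write $A^g$ for the image of $A$ under a rotation $g$.

\subsection{Clustering}

Clustering from a gap is familiar for lattice systems \cite{HK,NS}. Here the local terms of $H$ are not uniformly bounded, so we argue differently. We combine a representation of Helffer--Sj\"ostrand type \cite{HS} with the exponential weights of Davies \cite{Dav}. The auxiliary operator $\mathcal L$ below is closely related to those used in \cite{ST}.

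\begin{proposition}\label{cluster}
Let $A,B$ be observables whose supports are at distance at least $r$, and let ${:}AB{:}$ be their normal ordered product. Then
\[
\widehat A\,\widehat B\approx P\,{:}AB{:}\,P\approx\widehat B\,\widehat A .
\]
\end{proposition}

\begin{proof}
By \eqref{ccr}, $AB\approx{:}AB{:}\approx BA$. It remains to show that $PA(1-P)BP\approx0$.

Define $Q:\mathcal H_N\to L^2(\mu;\mathcal H_{N-3})$ by $(Q\Phi)(x)=b(x)^3\Phi$, so that $H=Q^\dagger Q$. Then $QH=\mathcal LQ$, where
\begin{gather*}
(\mathcal L\xi)(x)=H\xi(x)+\int K(x,y)\xi(y)\,d\mu(y),\\
K(x,y)=[b(x)^3,b(y)^{\dagger3}]=9k\,b(y)^{\dagger2}b(x)^2+18k^2\,b(y)^\dagger b(x)+6k^3,\qquad k=k(x,y).
\end{gather*}
The operator $b(y)^{\dagger j}b(y)^j$ is a monic polynomial of degree $j$ in the number operator $\varrho(y)$. Hence \eqref{pointwise} gives $b(y)^{\dagger j}b(y)^j\leq\epsilon H+C_\epsilon$ for $j\leq2$ and every $\epsilon>0$. By the Cauchy--Schwarz inequality, after renaming $\epsilon$,
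\[
|\langle\xi(x),K(x,y)\xi(y)\rangle|\leq|k(x,y)|\big(e(x)+e(y)\big),\qquad e(x)=\langle\xi(x),(\epsilon H+C_\epsilon)\xi(x)\rangle .
\]
Let $\omega(x)$ be the distance from $x$ to the support of $B$. Conjugation by $e^\omega$ leaves the term $H$ in $\mathcal L$ unchanged, and multiplies $K(x,y)$ by at most $e^{d(x,y)}$. The integrals $\int|k(x,y)|e^{d(x,y)}d\mu(y)$ are bounded uniformly in $x$ and $N$. Choosing $\epsilon$ small, we obtain $\operatorname{Re}(e^\omega\mathcal Le^{-\omega})\geq-C_1$ with an absolute constant $C_1\geq1$. Thus
\begin{equation}\label{davies}
\|e^\omega e^{-t\mathcal L}e^{-\omega}\|\leq e^{C_1t},\qquad t\geq0.
\end{equation}

Let $\Phi,\Phi'\in\mathcal Z$ be unit vectors, and put $\xi=QB\Phi$ and $\xi'=QA^\dagger\Phi'$. Since $\xi(x)=[b(x)^3,B]\Phi$, we have $\|\xi(x)\|\leq N^Ce^{-\omega(x)^2/4}$. The same bound holds for $\xi'$ with the distance to the support of $A$. Hence $\|e^\omega\xi\|\leq N^C$ and $\|e^{-\omega}\xi'\|\leq N^Ce^{-r}$. For any $\tau>0$,
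\[
\langle\Phi',A(1-P)B\Phi\rangle=\int_0^\tau\langle\xi',e^{-t\mathcal L}\xi\rangle\,dt+\langle\Phi',A(e^{-\tau H}-P)B\Phi\rangle .
\]
The first term is at most $N^Ce^{C_1\tau-r}$ by \eqref{davies}. The second is at most $N^Ce^{-4\tau/15}$ by Theorem \ref{gap}. Take $\tau=r/2C_1$.
\end{proof}

This is the only place where the proof of Theorem \ref{main} uses the gap.

\subsection{Transport of discs}

We start with an elementary fact about paths.

\begin{lemma}\label{path}
Let $x,x'$ be at distance at least $s$ from $m$ given points, where $m$ is bounded and $s=o(\sqrt N)$. Then $x$ and $x'$ are joined by a path of length $O(\sqrt N)$ that stays at distance at least $s/4m$ from these points.
\end{lemma}

\begin{proof}
Put a disc of radius $s/4m$ around each point. Whenever two discs meet, replace them by a disc that contains both and whose radius is the sum of theirs. This ends with disjoint discs of total radius $s/4$. Each contains one of the given points, so none contains $x$ or $x'$. Follow a geodesic from $x$ to $x'$, making detours along the boundary circles.
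\end{proof}

We now move discs by rotation generators that are cut off near the moving disc. They play the part of the asymptotic magnetic translations in \cite{Eum}. Call a family of rotations $(g_i)$ \emph{separated} if the points $g_i0$ have mutual distances at least $R$.

\begin{lemma}\label{transport}
Let $(g_i)_{i\leq m}$ and $(g_i')_{i\leq m}$ be two separated families, with $m\leq4M+4$. There is a unitary operator $U$ on $\mathcal Z$ such that
\[
U\,\widehat{A^{g_i}}\,U^\dagger\approx\widehat{A^{g_i'}}
\]
for every $i$ and every observable $A$ supported in $B(0,r)$.
\end{lemma}

\begin{proof}
Since $R=o(\sqrt N)$, we can pass through an intermediate separated family whose points are at distance at least $R$ from all the $g_i0$ and $g_i'0$. We may therefore assume that only $g_1$ changes. By Lemma \ref{path}, there is a path $g(t)$ of bounded length in $SU(2)$, from $g_1$ to $g_1'$, such that $g(t)0$ stays at distance at least $4r$ from the other points.

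By \eqref{rot}, $\frac{d}{dt}A^{g(t)}=-i[J_t,A^{g(t)}]$, where $J_t=\int j_t\,\varrho\,d\mu$ commutes with $P$, and $j_t$ is real and of size $O(N)$. Let $J'_t$ be the same integral restricted to $B(g(t)0,2r)$. Solve $i\dot U_t=\widehat{J'_t}\,U_t$ with $U_0=1$. Then
\[
\frac d{dt}\Big(U_t^\dagger\,\widehat{A^{g(t)}}\,U_t\Big)=iU_t^\dagger\big[\widehat{J_t'}-\widehat{J_t},\widehat{A^{g(t)}}\big]U_t,\qquad
\frac d{dt}\Big(U_t^\dagger\,\widehat{A^{g_i}}\,U_t\Big)=iU_t^\dagger\big[\widehat{J_t'},\widehat{A^{g_i}}\big]U_t
\]
for $i\neq1$. In both commutators the supports are at distance at least $r$. Apply Proposition \ref{cluster} and integrate in $t$.
\end{proof}

\subsection{A zero mode has at most $M$ defects}

The difference of two rotated copies of an observable tests for an inhomogeneity. The next proposition says that $M+1$ such tests cannot all succeed.

\begin{proposition}\label{exclusion}
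Let $A_0,\dots,A_M$ be self-adjoint observables supported in $B(0,r)$, and let $g_0,g_0',\dots,g_M,g_M'$ be separated. Then
\[
Y:=\prod_{i=0}^M\Big(\widehat{A_i^{g_i}}-\widehat{A_i^{g_i'}}\Big)\approx0 .
\]
\end{proposition}

\begin{proof}
Let $\mathsf d=\dim\mathcal Z$ and $n=\lceil(2\mathsf d)^{1/(M+1)}\rceil$. By Lemma \ref{zero} and \eqref{range}, $nR^2\leq Cc_0^2N$. If $c_0$ is small, we can therefore choose a separated family of $2(M+1)n$ rotations $g_{i,j},g'_{i,j}$, with $0\leq i\leq M$ and $1\leq j\leq n$. For $I=(j_0,\dots,j_M)$, let $Y_I$ be the self-adjoint part of
\[
\prod_{i=0}^M\Big(\widehat{A_i^{g_{i,j_i}}}-\widehat{A_i^{g'_{i,j_i}}}\Big).
\]
There are $\mathsf m=n^{M+1}$ of these operators, and $2\mathsf d\leq\mathsf m\leq N^C$. They have three properties.

First, by Proposition \ref{cluster}, each $Y_I$ agrees with the displayed product up to $\approx$, and $[Y_I,Y_J]\approx0$. Second, by Lemma \ref{transport}, each $Y_I$ is unitarily conjugate to $Y$ up to $\approx$. Hence $\tr Y_I^2\approx t$, where $t=\tr Y^\dagger Y$. Third, suppose that $I$ and $J$ differ in the entry $i$. Apply Lemma \ref{transport} to interchange the two rotations in the $i$th factor of $Y_I$, keeping all other rotations in $Y_I$ and $Y_J$ fixed. This sends $Y_I$ to $-Y_I$ and $Y_J$ to $Y_J$, up to $\approx$. Hence $\tr Y_IY_J\approx0$ for $I\neq J$.

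Let $W=\sum_IY_I\otimes Y_I$, and let $\mathsf S$ be the swap on $\mathcal Z\otimes\mathcal Z$. Since $W^2\geq0$, we have $\tr(W^2\mathsf S)\leq\tr W^2$. That is,
\[
\sum_{I,J}\tr(Y_IY_JY_IY_J)\leq\sum_{I,J}(\tr Y_IY_J)^2\approx\mathsf m\,t^2 .
\]
On the other hand, approximate commutativity and the Cauchy--Schwarz inequality give
\[
\sum_{I,J}\tr(Y_IY_JY_IY_J)\approx\tr\Big[\Big(\sum_IY_I^2\Big)^2\Big]\geq\frac1{\mathsf d}\Big(\sum_I\tr Y_I^2\Big)^2\approx\frac{\mathsf m^2t^2}{\mathsf d}\geq2\mathsf m\,t^2 .
\]
Therefore $t\approx0$, and $\|Y\|\leq\sqrt t$.
\end{proof}

A quasi-hole pinned at $\eta_a$ is a defect, because the pair density vanishes there. Thus $M$ pinned quasi-holes leave no room for another one.

\begin{proposition}\label{homog}
Let $\eta\in\mathcal C_R$, and let $A$ be an observable supported in $B(0,r)$. Suppose that $g0$ and $g'0$ are at distance at least $R$ from all the $\eta_a$. Then for every $\Phi\in\mathcal Z$,
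\begin{equation}\label{homogeq}
\big\|\big(\widehat{A^g}-\widehat{A^{g'}}\big)\Phi\big\|\leq N^C\sum_{a=1}^M\|b(\eta_a)^2\Phi\|+N^Ce^{-cr}\|\Phi\| .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $A$ is self-adjoint. By comparing both copies with a third one, we may also assume that $d(g0,g'0)\geq R$. Let $F=\widehat{A^g}-\widehat{A^{g'}}$. Choose $y_1,\dots,y_M$ so that the $2M+2$ points $g0,g'0,\eta_a,y_a$ have mutual distances at least $R$. By Proposition \ref{exclusion},
\[
\prod_{a=1}^M\big(\widehat h(y_a)-\widehat h(\eta_a)\big)\,F\approx0 .
\]
Apply this to $\Phi$, expand, and commute the factors $\widehat h(\eta_a)$ to the right. It follows that $\|\widehat h(y_1)\cdots\widehat h(y_M)F\Phi\|$ is bounded by the right side of \eqref{homogeq}.

With the other points fixed, $y_1$ ranges over the complement of $2M+1$ discs of radius $R$. By Lemma \ref{zero}, the mean of $\widehat h(y_1)$ over this set has an inverse of norm at most $6$. So we can remove the factor $\widehat h(y_1)$ at the cost of a factor $6$ in the bound. Remove $\widehat h(y_2),\dots,\widehat h(y_M)$ in the same way.
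\end{proof}

The case $g0=g'0$ is allowed, so the proposition gives isotropy as well as homogeneity.

\section{Ward identities and the physical $L^2$ metric}\label{sec4}

\subsection{Exact identities}

Let $X=(v,f)$ consist of a meromorphic vector field $v\,\partial_z$ and a meromorphic function $f$. Define
\begin{gather*}
D_X=\sum_j\Big(v(z_j)\partial_{z_j}-\frac{N_\Phi}2v'(z_j)+f(z_j)\Big),\qquad
D^a_X=v(\eta_a)\partial_{\eta_a}-\frac\kappa2v'(\eta_a)+\frac12f(\eta_a),\\
m_X=f-\frac{N_\Phi+2}2\dv v .
\end{gather*}
The terms of $D_X$ and $D_X^a$ that contain $v$ are Lie derivatives of the differentials in (B2). Hence these three definitions do not depend on the choice of stereographic coordinate. If $X=(v,0)$ with $v$ a polynomial of degree at most two, then (B2) and \eqref{rot} give
\begin{equation}\label{global}
\int m_X(y)\,\varrho(y)\Psi\,d\mu(y)+\sum_aD_X^a\Psi=0,\qquad\int m_X\,d\mu=0 .
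\end{equation}

We need analogues of \eqref{global} in which $X$ has a pole. For a point $x$, let $w=(z-x)/(1+\bar xz)$ be the stereographic coordinate centered at $x$, and put
\[
X_1^x=\big(0,\;w^{-1}\big),\qquad X_2^x=\big(w^{-1}\partial_w,\;-(\kappa+2)\,w^{-2}\big).
\]
In the coordinate $z$,
\begin{equation}\label{expand}
\frac1w=\bar x+\frac{1+|x|^2}{z-x},\qquad
\frac1w\partial_w=\Big(\frac{(1+|x|^2)^2}{z-x}+q_x(z)\Big)\partial_z,
\end{equation}
where $q_x$ is a polynomial of degree at most two. For $X=X_s^x$, the function $m_X$ changes sign under the rotation by $\pi/s$ about $x$, and $|m_X(y)|\leq N^Cd(x,y)^{-2}$.

\begin{lemma}\label{ward}
Every block $\Psi$ lies in $\mathcal Z$ and satisfies $b(\eta_a)^2\Psi=0$ for all $a$. If $x$ is distinct from the $\eta_a$ and $X=X_s^x$ with $s\in\{1,2\}$, then
\begin{equation}\label{wardeq}
\int m_X(y)\,\chi_x(y)\,d\mu(y)+\widehat h(x)\sum_aD_X^a\Psi=\widehat S\,\Psi,\qquad \chi_x(y)=P\,b(x)^{\dagger2}\varrho(y)b(x)^2\Psi .
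\end{equation}
Here $S$ is an observable supported in $B(x,1)$ that changes sign under the rotation by $\pi/s$ about $x$. Moreover,
\begin{equation}\label{chi}
\|\chi_x(y)\|\leq N^Cd(x,y)\,\|\Psi\| .
\end{equation}
\end{lemma}

\begin{proof}
We use the notation of (B3). Give $w_i$ the charge $e_i=1$ if it is a particle and $e_i=1/2$ if it is a quasi-hole. Put
\[
\mathcal J=\prod_{i<j}(w_i-w_j)^{e_ie_j},\qquad\Lambda(x)=\prod_i(x-w_i)^{e_i},\qquad E(x)=\frac{\Lambda'}{\Lambda}=\sum_i\frac{e_i}{x-w_i},
\]
and expand $\Psi|_{z_1=x+u,\,z_2=x-u}=\Psi^{(0)}+u^2\Psi^{(2)}+O(u^4)$. By \eqref{MRstate} and (B3),
\[
\Psi^{(0)}=\Lambda^2\mathcal J\mathcal F^-,\qquad\Psi^{(2)}=E'\Psi^{(0)}+8\Lambda^2\mathcal J\,T\mathcal F^- .
\]
Here $\mathcal J\mathcal F^-$ is a block with $N-2$ particles, and $\Lambda^2=\prod_{j\geq3}(x-z_j)^2\prod_a(x-\eta_a)$. This proves the first assertion.

Let $T_{\rm tot}$ be $T$ with $\Delta_i$ replaced by $\Delta_i+e_i^2/2$. By partial fractions,
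\[
\sum_i\Big(\frac{e_i^2/2}{(x-w_i)^2}+\frac{\partial_{w_i}\log\mathcal J}{x-w_i}\Big)=\frac{E^2}2,\qquad
\sum_i\frac{\partial_{w_i}\log\Lambda^2}{x-w_i}=2E' .
\]
Hence $\Psi^{(2)}=(8T_{\rm tot}-4E^2-15E')\Psi^{(0)}$. Since $\partial_x^2\Psi^{(0)}=(4E^2+2E')\Psi^{(0)}$, the two-body term $E^2$ can be eliminated:
\[
\partial_x\Psi^{(0)}=2E\,\Psi^{(0)},\qquad\Psi^{(2)}+\partial_x^2\Psi^{(0)}=(8T_{\rm tot}-13E')\,\Psi^{(0)} .
\]
At $x=0$, the operator $-E$ is $D_X+\sum_aD_X^a$ for $X=X_1^0$, where $D_X$ acts on $z_3,\dots,z_N$. Likewise,
\[
-T_{\rm tot}+\frac{13}8E'=\sum_{j\geq3}\Big(\frac{\partial_{z_j}}{z_j}-\frac{21}{8z_j^2}\Big)+\sum_a\Big(\frac{\partial_{\eta_a}}{\eta_a}-\frac1{\eta_a^2}\Big)
\]
is $D_X+\sum_aD_X^a$ for $X=X_2^0$, because $N_\Phi/2-(\kappa+2)=-21/8$ and $\kappa/2-(\kappa+2)/2=-1$.

In both cases, $(D_X+\sum_aD_X^a)\,b(0)^2\Psi$ is therefore a combination of Taylor coefficients of $\Psi$ in $(z_1,z_2)$, of total degree $s$. By Cauchy's formula on the circle $d(y,0)=1$, it is a superposition of the vectors $b(y_1)b(y_2)\Psi$, with coefficients of total variation at most $N^C$. Multiplying by $b(0)^{\dagger2}$ defines $S$.

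Since $b(0)^2\Psi$ is divisible by $\prod_jz_j^2$, the integration by parts in \eqref{rot} has no boundary term at the origin. It gives $D_Xb(0)^2\Psi=\int m_X\,\varrho\,b(0)^2\Psi\,d\mu$. This proves \eqref{wardeq} for $x=0$. The general case follows by rotating, using (B2), and by continuity if some $\eta_a$ is antipodal to $x$.

Finally, \eqref{chi} holds because $b(x)^3\Psi=0$, and $b(y)$ is within $C\sqrt N\,d(x,y)$ of $b(x)$ up to a phase.
\end{proof}

\subsection{The Ward identity of a single quasi-hole}

We now show that \eqref{global} holds for each quasi-hole separately. This makes precise, for the present state, the expectation of \cite{Read} that displacing a quasi-hole is a local operation. In this subsection, the error in $\approx$ carries a factor $\|\Psi(\eta)\|$.

\begin{proposition}\label{local}
Let $\eta\in\mathcal C_{10R}$, let $B_a=B(\eta_a,R)$, and let $\Psi$ be a block. Then $\widehat\varrho(y)\Psi\approx\varrho_0\Psi$ for $y\notin\bigcup_aB_a$. If $X=(v,f)$, where $v$ is a polynomial of degree at most two, $f$ is constant, and the coefficients are bounded, then for each $a$,
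\begin{equation}\label{localeq}
D_X^a\Psi+\int_{B_a}m_X(y)\big(\widehat\varrho(y)-\varrho_0\big)\Psi\,d\mu(y)\approx0 .
\end{equation}
\end{proposition}

\begin{proof}
The statement is rotation invariant, so we choose the coordinate such that all the discs $B(\eta_a,5R)$ lie in $|z|\leq C$. Let $\Omega$ be the set of points at distance at least $2R$ from all the $\eta_a$. It contains the annuli $\mathcal A_a=\{2R\leq d(x,\eta_a)\leq4R\}$ and their middle circles $\Gamma_a$. Let $\bar h$ and $\bar\varrho$ be the means of $\widehat h$ and $\widehat\varrho$ over $\Omega$. Lemma \ref{zero} gives $\bar h\geq1/6$. Since $b(\eta_a)^2\Psi=0$, Proposition \ref{homog} gives
\begin{equation}\label{flat}
\widehat h(x)\Psi\approx\bar h\Psi\quad(x\in\Omega),\qquad
\widehat\varrho(y)\Psi\approx\bar\varrho\,\Psi\quad\Big(y\notin\bigcup_aB_a\Big).
\end{equation}

\emph{Step 1: a rough bound on the derivative.} Let $\mathcal N=\max_a\|\partial_{\eta_a}\Psi\|$. We claim that
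\begin{equation}\label{rough}
\mathcal N\leq N^C\|\Psi\| .
\end{equation}
Differentiating $\Psi(\eta;\eta_b,\eta_b,\,\cdot\,)=0$ gives $\|b(\eta_b)^2\partial_{\eta_a}\Psi\|\leq N^C\|\Psi\|$ for all $a,b$. Since $\partial_{\eta_a}\Psi\in\mathcal Z$, Proposition \ref{homog} yields
\[
\|(\widehat h(x)-\bar h)\partial_{\eta_a}\Psi\|\leq N^C\|\Psi\|+N^Ce^{-cr}\mathcal N,\qquad x\in\Omega .
\]
Now use \eqref{wardeq} with $X=X_2^x$ and $x\in\Gamma_a$. The integral is at most $N^C\|\Psi\|$ by \eqref{chi}. So is the contribution of the polynomial $q_x$ in \eqref{expand}, by \eqref{global}, and so are the terms without $\eta$-derivatives. Hence
\[
\Big\|\widehat h(x)\sum_b\frac{\partial_{\eta_b}\Psi}{x-\eta_b}\Big\|\leq N^C\|\Psi\| .
\]
Replace $\widehat h(x)$ by $\bar h$, integrate over $\Gamma_a$, and invert $\bar h$. We get $\mathcal N\leq N^C\|\Psi\|+N^Ce^{-cr}\mathcal N$, which proves \eqref{rough} if $C_0$ is large. This step works equally well on $\mathcal C_{9R}$.

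\emph{Step 2: the factor $\widehat h(x)$ can be removed.} For $X$ holomorphic near the discs $B_a$, define
\[
\Theta_a(X)=D_X^a\Psi+\int_{B_a}m_X(y)\big(\widehat\varrho(y)-\bar\varrho\big)\Psi\,d\mu(y),\qquad\Theta(X)=\sum_a\Theta_a(X).
\]
These vectors depend linearly on $X$. All the $X$ that occur below have $C^1$ norm at most $N^C$ on the discs. We claim that, for $x\in\Omega$,
\begin{equation}\label{remove}
\widehat h(x)\,\Theta(X)\approx0\quad\Longrightarrow\quad\Theta(X)\approx0 .
\end{equation}
Let $F=\widehat h(x)-\widehat h(x')$ with $x'\in\Omega$. It suffices to show that $F\Theta(X)\approx0$, since we can then average over $x'$ and invert $\bar h$. We check the four kinds of vectors that make up $\Theta(X)$.
\begin{itemize}
\item We have $F\Psi\approx0$ by \eqref{flat}.
\item For $y\in B_a$, the operator $\widehat\varrho(y)$ commutes with $F$ up to $\approx$, so $F\widehat\varrho(y)\Psi\approx0$.
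\item By \eqref{flat}, $\bar\varrho\,\Psi\approx\widehat\varrho(y)\Psi$ for a point $y\in\Omega$ far from $x$ and $x'$, so $F\bar\varrho\,\Psi\approx0$.
\item By \eqref{rough} and Gronwall's inequality, $\|\Psi\|$ at most doubles when $\eta_a$ varies in a disc of radius $N^{-C}$. Proposition \ref{homog} gives $F\Psi\approx0$ throughout this disc. By Cauchy's estimate, $F\partial_{\eta_a}\Psi\approx0$.
\end{itemize}

\emph{Step 3: isotropy.} Let $x\in\mathcal A_a$ and $X=X_s^x$, and let $g$ be the rotation by $\pi/s$ about $x$. We evaluate the terms of \eqref{wardeq}. Since $S^g=-S$, Proposition \ref{homog} gives $\widehat S\Psi\approx0$.

For $y\in B(x,r)$, the same proposition gives $\chi_x(y)\approx\chi_x(gy)$. Taking the geometric mean of this bound and \eqref{chi}, we obtain
\[
\|\chi_x(y)-\chi_x(gy)\|\leq N^Ce^{-cr}d(x,y)^{1/2}\|\Psi\| .
\]
As $m_X(gy)=-m_X(y)$ and $d(x,y)^{-3/2}$ is integrable, the part of the integral over $B(x,r)$ is $\approx0$.

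For $y\notin B(x,r)$, Proposition \ref{cluster} gives $\chi_x(y)\approx\widehat h(x)\widehat\varrho(y)\Psi$. The integral of $m_X$ over this region is zero, so we may replace $\widehat\varrho(y)$ by $\widehat\varrho(y)-\bar\varrho$. By \eqref{flat}, only the discs $B_b$ then contribute. Thus \eqref{wardeq} becomes $\widehat h(x)\Theta(X)\approx0$, and \eqref{remove} applies. The same subtraction can be made in \eqref{global}. We conclude that
\begin{equation}\label{three}
\Theta(X_1^x)\approx0,\qquad\Theta(X_2^x)\approx0,\qquad\Theta(v,0)\approx0
\end{equation}
for $x\in\mathcal A_a$ and for polynomials $v$ of degree at most two.

\emph{Step 4: isolating one quasi-hole.} The function $\varphi(x)=\Theta\big(0,(z-x)^{-1}\big)$ is holomorphic on $\mathcal A_a$. By \eqref{expand} and the first relation in \eqref{three},
\[
\varphi(x)\approx-\frac{\bar x}{1+|x|^2}\,\Theta(0,1).
\]
Integrate over the boundary of $\mathcal A_a$. The left side gives zero. By Stokes' theorem, the right side gives $-2i\,\Theta(0,1)\int_{\mathcal A_a}(1+|x|^2)^{-2}d^2x$, and this integral is at least $c/N$. Hence $\Theta(0,1)\approx0$. It follows that $\varphi\approx0$ on $\mathcal A_a$, and then that $\varphi'\approx0$ on $\Gamma_a$.

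The function part of $X_2^x$ is a combination of $1$, $(z-x)^{-1}$ and $(z-x)^{-2}$, so its contribution to $\Theta(X_2^x)$ is $\approx0$ for $x\in\Gamma_a$. By \eqref{expand} and the other two relations in \eqref{three}, we now have
\[
\Theta\big((z-x)^{-1},0\big)\approx0,\qquad\Theta\big(0,(z-x)^{-1}\big)\approx0,\qquad x\in\Gamma_a .
\]
Multiply the first by $v(x)$ and the second by $f$, and integrate over $\Gamma_a$. The circle $\Gamma_a$ encloses $B_a$ and no other $B_b$. By Cauchy's formula, $\Theta_a(v,f)\approx0$.

It remains to identify $\bar\varrho$. We have $\int\varrho\,d\mu=N$, and $\mu$ has total mass $N_\Phi+1$. So by \eqref{flat},
\[
0\approx\Theta(0,1)\approx\Big(\frac M2+N-(N_\Phi+1)\bar\varrho\Big)\Psi .
\]
Since $N+M/2=N_\Phi+2$, this says that $\bar\varrho\,\Psi\approx\varrho_0\Psi$. Both assertions follow.
\end{proof}

\subsection{Proof of the main result}

Let $\eta(t)$ be a path of unit speed in $\mathcal C_{10R}$. Let $v_a$ generate the rotation that has $v_a(\eta_a)=\dot\eta_a$ and whose axis is perpendicular to $\eta_a$. Then $\dv v_a$ vanishes at $\eta_a$ and has mean zero on $B_a$. For $X=(v_a,0)$ we therefore have
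\[
D_X^a=\dot\eta_a\Big(\partial_{\eta_a}-\frac{\kappa\bar\eta_a}{1+|\eta_a|^2}\Big).
\]
Define
\[
V(t)=\frac{N_\Phi+2}2\sum_a\int_{B_a}i\dv v_a(y)\,\varrho(y)\,d\mu(y).
\]
This is a real one-body potential, supported near the moving quasi-holes. Sum \eqref{localeq} over $a$ and use the definitions of $\widetilde\Psi$ and $\vartheta$. For every block we obtain
\begin{equation}\label{schr}
\Big\|\Big(i\frac d{dt}-\widehat V(t)\Big)e^{-i\vartheta(t)}\widetilde\Psi(\eta(t))\Big\|\leq N^Ce^{-cr}\,\|\widetilde\Psi(\eta(t))\| .
\end{equation}
Thus analytic continuation of the blocks agrees with a unitary evolution, up to a small error.

\begin{proof}[Proof of Theorem \ref{main}]
Take $r=\delta\ell$, with $\delta\leq c_0$ so small that $10R\leq\ell/8M$. If the constant $C$ in the theorem is large, then \eqref{range} holds, and every error $N^Ce^{-cr}$ below is at most $e^{-c'\ell}$ for some $c'>0$.

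\emph{The norm.} Since $\widehat V$ is self-adjoint, \eqref{schr} gives
\begin{equation}\label{norm}
\big|\,d\|\widetilde\Psi\|^2\,\big|\leq N^Ce^{-cr}\|\widetilde\Psi\|^2\qquad\text{on }\mathcal C_{10R}
\end{equation}
for every block. The mean of $\|\widetilde\Psi_\alpha\|^2$ over $\alpha$ is single-valued by (B4). Let $C_N$ be its value at a fixed configuration with macroscopic separations. If $C_N$ were zero, \eqref{norm} would make the blocks vanish on an open set, contrary to (B1). By Lemma \ref{path}, any two configurations in $\mathcal C_\ell$ are joined in $\mathcal C_{10R}$ by a path of length $O(\sqrt N)$: move the points one at a time through an intermediate configuration far from both. So the mean is $C_N(1+O(N^Ce^{-cr}))$ on $\mathcal C_\ell$, and also along the paths used below.

\emph{Parts (i) and (iii).} Let $A$ be the identity, or a monomial as in (iii), supported in $B(x,r)$. Consider the matrix
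\[
\mathsf A_{\alpha\beta}(\eta)=C_N^{-1}\langle\widetilde\Psi_\alpha,A\widetilde\Psi_\beta\rangle .
\]
Suppose that the moving quasi-holes stay at distance at least $2R$ from $x$. Then $[\widehat V,\widehat A]\approx0$ by Proposition \ref{cluster}, and \eqref{schr} gives $\frac d{dt}\mathsf A\approx0$.

Given $\eta\in\mathcal C_\ell$, label the quasi-holes so that $\eta_1$ is nearest to $x$. The others are at distance at least $\ell/2$ from $x$. Choose a disc of radius $M\ell$ at distance at least $\ell$ from $x$, from $\infty$ and from all the $\eta_a$. Using Lemma \ref{path}, move $\eta_2,\dots,\eta_M$ one at a time to positions spaced $\ell$ apart on a diameter of this disc. The moving point stays at distance at least $\ell/8M$ from $x$ and from the other quasi-holes. Hence $\mathsf A$ is unchanged up to $\approx$.

In the new position, exchange neighbouring quasi-holes by half turns. The monodromies of these paths are $\mathsf M_2,\dots,\mathsf M_{M-1}$, after one unitary change of basis. Therefore
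\[
\mathsf M_a^\dagger\,\mathsf A\,\mathsf M_a\approx\mathsf A,\qquad2\leq a\leq M-1 .
\]
The linear map $\mathsf A\mapsto(\mathsf M_a^\dagger\mathsf A\mathsf M_a-\mathsf A)_a$ does not depend on $N$. By irreducibility, its kernel consists of the scalar matrices. So $\mathsf A$ is scalar up to $\approx$. This proves (iii).

For $A=1$, the scalar is $1$ up to $\approx$, by the choice of $C_N$. This gives the bound on $\mathsf E_N$ in (i). The bound on $d\mathsf E_N$ follows from \eqref{norm} by polarization. Different branches differ by unitary matrices, so the bounds hold on all of them.

\emph{Part (ii).} By (i), the connection form is
\[
\mathbf G_N^{-1}\partial\mathbf G_N=\kappa\sum_a\frac{\bar\eta_a\,d\eta_a}{1+|\eta_a|^2}\,\mathbf 1+O(e^{-c\ell}).
\]
The first term integrates to $i\vartheta$ along a braid, and the frame returns multiplied by $\mathsf M$. This gives the claim when $Le^{-c\ell}\leq1$. Otherwise the claim is trivial, because the holonomy preserves $\mathbf G_N$ and so has bounded norm.

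\emph{Part (iv).} This is Proposition \ref{local} with $X=(0,1)$.
\end{proof}

\paragraph{Braiding by a local electric field.}
Equation \eqref{schr} also shows how to perform the braid. Take a smooth path in $\mathcal C_\ell$ and evolve with $H+\epsilon V(\epsilon t)$. In rescaled time the equation is $i\dot\Phi=(\epsilon^{-1}H+V)\Phi$. If $\Phi_0\in\mathcal Z$ solves $i\dot\Phi_0=\widehat V\Phi_0$, then $\Phi_0-\epsilon H^{-1}(1-P)V\Phi_0$ solves the full equation up to $O(\epsilon)$ at fixed $N$. So as $\epsilon\to0$, the evolution of zero modes converges to the one generated by $\widehat V$. By \eqref{schr}, it acts on the blocks as $e^{-i\vartheta}\mathsf M$, up to the error in (ii).

\section{Conclusion}

We proved that the conformal blocks of the bosonic Moore--Read state are asymptotically orthonormal in the physical metric, up to a common factor. Their Berry holonomy is the Ising representation of the braid group, including the abelian phase, and their local density matrices agree. The screening that is usually assumed was derived here from the spectral gap, the polynomial count of zero modes, and rotation invariance.

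Several questions remain. Our estimates lose powers of $N$, so they do not cover separations that stay bounded as $N\to\infty$. We did not prove a gap for the pinned Hamiltonian $H+\sum_ah(\eta_a)$, although the braiding procedure above does not need one. We also did not treat the fermionic Pfaffian at $\nu=1/2$. A planar gap for that model is announced in \cite{ST}; adapting our argument would require the gap on the sphere, together with fermionic versions of Proposition \ref{cluster} and Lemmas \ref{zero} and \ref{ward}. Finally, it would be interesting to extend the result to the higher genus surfaces of \cite{Eum}, where there are no rotations.

\appendix

\section{Two facts about zero modes}\label{app}

We prove Lemma \ref{zero}. For $0\leq j\leq N_\Phi$, let $a_j$ send a symmetric polynomial to the coefficient of $z_1^j$ in it. These maps commute, and $a_j$ is proportional to the annihilation operator $b_j$ of the normalized orbital $z^j$. On zero modes,
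\begin{equation}\label{cube}
\Big(\sum_ja_jx^j\Big)^3=0 .
\end{equation}

\paragraph{The dimension.}
We use the monomial argument of \cite{SF}. The monomials $\prod_ja_j^{n_j}$ of degree $N$ span the dual of $\mathcal Z$. Each coefficient of \eqref{cube} contains exactly one monomial whose indices differ by at most one, and this monomial has the smallest sum of squared indices. Hence a monomial with $n_j+n_{j+1}\geq3$ for some $j$ is a combination of monomials with larger $\sum_jj^2n_j$. It follows that the monomials with all $n_j+n_{j+1}\leq2$ already span.

Put $n_{-1}=n_{N_\Phi+1}=0$. Such a monomial is determined by the nonnegative integers $2-n_j-n_{j+1}$, for $-1\leq j\leq N_\Phi$. Their sum is $2(N_\Phi+2)-2N=M$. So there are at most $(N_\Phi+2)^M$ such monomials.

\paragraph{The pair density.}
The first four coefficients of \eqref{cube} give
\[
a_0^3=0,\qquad a_0^2a_1=0,\qquad a_0a_1^2+a_0^2a_2=0,\qquad a_1^3+6a_0a_1a_2+3a_0^2a_3=0 .
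\]
Multiplying the third relation by $a_1$ gives $a_0a_1^3=0$. Multiplying the fourth by $a_1^2$ then gives $a_1^5=0$. So in a zero mode the occupation numbers $n_j=b_j^\dagger b_j$ satisfy $n_0\leq2$ and $n_1\leq4$. Checking the cases $n_0=0,1,2$, we find
\[
n_1\leq n_0n_1+4-4n_0+2n_0(n_0-1).
\]

Take the expectation in a normalized zero mode and average over all rotations of the state. By Schur's lemma, $n_0$ and $n_1$ both average to $\nu_N=N/(N_\Phi+1)$. The term $n_0(n_0-1)=h(0)$ averages to the mean $\mathsf h$ of $\langle h(x)\rangle$ over the sphere. The term $n_0n_1$ averages to $\mathsf h/2$, because $2^{-1/2}b_0^{\dagger2}|0\rangle$ and $b_0^\dagger b_1^\dagger|0\rangle$ are unit vectors in the same irreducible representation. Therefore
\[
\mathsf h\geq\tfrac25(5\nu_N-4),
\]
which is at least $1/3$ for large $N$, since $\nu_N\to1$. Finally, $n_0\leq2$ implies $0\leq\widehat h(x)\leq2$. Removing at most $1/12$ of the sphere thus leaves a mean of at least $1/3-2/12=1/6$. \qed

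\begin{thebibliography}{99}

\bibitem{MR} G.~Moore and N.~Read, \emph{Nonabelions in the fractional quantum Hall effect}, Nucl. Phys. B \textbf{360} (1991) 362.

\bibitem{HHSV} T.~H.~Hansson, M.~Hermanns, S.~H.~Simon and S.~F.~Viefers, \emph{Quantum Hall physics: hierarchies and conformal field theory techniques}, Rev. Mod. Phys. \textbf{89} (2017) 025005.

\bibitem{Eum} K.~Eum, \emph{Moore--Read construction and explicit monodromies of Laughlin states on Riemann surfaces}, arXiv:2608.19619.

\bibitem{NW} C.~Nayak and F.~Wilczek, \emph{$2n$-quasihole states realize $2^{n-1}$-dimensional spinor braiding statistics in paired quantum Hall states}, Nucl. Phys. B \textbf{479} (1996) 529.

\bibitem{AS} E.~Ardonne and G.~Sierra, \emph{Chiral correlators of the Ising conformal field theory}, J. Phys. A \textbf{43} (2010) 505402.

\bibitem{BGN} P.~Bonderson, V.~Gurarie and C.~Nayak, \emph{Plasma analogy and non-Abelian statistics for Ising-type quantum Hall states}, Phys. Rev. B \textbf{83} (2011) 075303.

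\bibitem{Read} N.~Read, \emph{Non-Abelian adiabatic statistics and Hall viscosity in quantum Hall states and $p_x+ip_y$ paired superfluids}, Phys. Rev. B \textbf{79} (2009) 045308.

\bibitem{TS} Y.~Tserkovnyak and S.~H.~Simon, \emph{Monte Carlo evaluation of non-Abelian statistics}, Phys. Rev. Lett. \textbf{90} (2003) 016802.

\bibitem{Bar} M.~Baraban, G.~Zikos, N.~Bonesteel and S.~H.~Simon, \emph{Numerical analysis of quasiholes of the Moore--Read wave function}, Phys. Rev. Lett. \textbf{103} (2009) 076801.

\bibitem{Wu} Y.-L.~Wu, B.~Estienne, N.~Regnault and B.~A.~Bernevig, \emph{Braiding non-Abelian quasiholes in fractional quantum Hall states}, Phys. Rev. Lett. \textbf{113} (2014) 116801.

\bibitem{Wang} T.-T.~Wang, H.~Q.~Trung, Q.~Xu, M.~Long, B.~Yang and Z.~Y.~Meng, \emph{Many-anyon braiding in non-Abelian fractional quantum Hall effect with hybrid Monte Carlo simulation}, arXiv:2608.17424.

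\bibitem{LLR} G.~Lambert, D.~Lundholm and N.~Rougerie, \emph{Quantum statistics transmutation via magnetic flux attachment}, Probab. Math. Phys. \textbf{4} (2023) 803.

\bibitem{ST} A.~Seidel and X.~Tang, \emph{A spectator-oscillator proof of a spectral gap for the bosonic Moore--Read parent Hamiltonian}, arXiv:2612.41373.

\bibitem{RR} N.~Read and E.~Rezayi, \emph{Quasiholes and fermionic zero modes of paired fractional quantum Hall states: the mechanism for non-Abelian statistics}, Phys. Rev. B \textbf{54} (1996) 16864.

\bibitem{BPZ} A.~A.~Belavin, A.~M.~Polyakov and A.~B.~Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nucl. Phys. B \textbf{241} (1984) 333.

\bibitem{Kit} A.~Kitaev, \emph{Anyons in an exactly solved model and beyond}, Ann. Phys. \textbf{321} (2006) 2.

\bibitem{HK} M.~B.~Hastings and T.~Koma, \emph{Spectral gap and exponential decay of correlations}, Commun. Math. Phys. \textbf{265} (2006) 781.

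\bibitem{NS} B.~Nachtergaele and R.~Sims, \emph{Lieb--Robinson bounds and the exponential clustering theorem}, Commun. Math. Phys. \textbf{265} (2006) 119.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. \textbf{74} (1994) 349.

\bibitem{Dav} E.~B.~Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. \textbf{109} (1987) 319.

\bibitem{SF} A.~V.~Stoyanovsky and B.~L.~Feigin, \emph{Functional models for representations of current algebras and semi-infinite Schubert cells}, Funct. Anal. Appl. \textbf{28} (1994) 55.

\end{thebibliography}

\end{document}
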